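\documentclass[reqno,12pt]{amsart}
\usepackage[left=1.1in,right=1.1in,top=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\af}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\title[Type I or exactly one bubble]{Finite time singularities of critical heat equations in dimensions four and five: Type I or exactly one bubble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite time singularities of
$$
u_t=\Delta u\quad\text{in }\R^4_+\times(0,T),\qquad -\partial_{x_4}u=u^2\quad\text{on }\R^3\times(0,T).
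$$
For every bounded initial datum, with no symmetry assumption and no energy bound, each blow-up point is of one of two kinds. Either the blow-up is of Type I near the point and has the one-dimensional self-similar profile, or the point is isolated and
$$
u(\cdot,t)=U_{\mu(t),\xi(t)}+u_*+o(1)\quad\text{in }H^1\text{ near the point},
$$
with exactly one bubble. Thus bubbles cannot collide, form towers, or sit on a self-similar singularity. The same alternative holds in dimensions $n=4,5$ for the critical boundary problem and for the energy-critical equation $u_t=\Delta u+|u|^{4/(n-2)}u$, at every blow-up point near which $u$ is bounded on one side. The main tool is a virial inequality which is uniform over all configurations of positive bubbles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the singularities of
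\begin{equation}\label{main}
\begin{cases}
u_t=\Delta u&\text{in }\R^4_+\times(0,T),\\
-\partial_{x_4}u=u^2&\text{on }\R^3\times(0,T).
\end{cases}
\end{equation}
The exponent is critical for the Sobolev trace embedding, and \eqref{main} is the extension, in the sense of \cite{ST}, of $(\partial_t-\Delta)^{1/2}u=u^2$ in $\R^3$. By a solution we always mean a classical solution which is bounded for $0\le t\le T'$ whenever $T'<T$. A point $q$ is a blow-up point if $u$ is unbounded in every neighborhood of $(q,T)$.

Two ways of blowing up are known. The first is that of the self-similar solution $(T-t)^{-1/2}\kappa(x/\sqrt{T-t})$, where
$$
\kappa(y)=\frac2\pi\int_0^\infty e^{-\sigma^2-\sigma y_4}\,d\sigma .
$$
The second is concentration of the stationary bubble
$$
U_{\mu,\xi}(x)=\frac{2\mu}{|x-\xi+\mu e_4|^2},\qquad \mu>0,\quad \xi\in\partial\R^4_+ .
$$
Fang, Wei and Zheng \cite{FWZ} construct solutions with one such bubble at each of finitely many prescribed points, with $\mu(t)$ of order $(T-t)|\log(T-t)|^{-2}$.

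One would like to know whether there is any other way. Several bubbles might collide at one point or concentrate inside one another. A bubble might form on top of a self-similar singularity. A Type II singularity might carry unbounded energy, or fail to be isolated. Our first result excludes all of this.

\begin{theorem}\label{thm1}
Let $u$ be a solution of \eqref{main} and let $q$ be a blow-up point at the time $T<\infty$. Then $q\in\partial\R^4_+$, and exactly one of the following holds.
\begin{enumerate}
\item[(i)] There is $C$ such that $|u(x,t)|\le C(T-t)^{-1/2}$ for $x$ near $q$, and, locally uniformly in $y$,
$$\sqrt{T-t}\;u(q+\sqrt{T-t}\,y,t)\to\kappa(y)\quad\text{as }t\nearrow T.$$
\item[(ii)] The point $q$ is isolated in the blow-up set. There are $C^1$ functions $\mu(t)$, $\xi(t)$ with $\mu+|\xi-q|=o(\sqrt{T-t})$, a radius $\varrho>0$ and a function $u_*$ such that
$$u(\cdot,t)-U_{\mu(t),\xi(t)}\to u_*\quad\text{in }H^1(B_\varrho(q))\quad\text{as }t\nearrow T.$$
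\end{enumerate}
\end{theorem}

The proof applies equally to the energy-critical heat equation in the whole space. Let $n\in\{4,5\}$ and $\alpha=\frac{n-2}2$, and let $F(u)$ be either $|u|^p$ or $|u|^{p-1}u$. We treat the two problems
\begin{align}
&u_t=\Delta u\ \text{ in }\R^n_+,\quad -\partial_{x_n}u=F(u)\ \text{ on }\partial\R^n_+,&&p=\tfrac n{n-2},\tag{B}\\
&u_t=\Delta u+F(u)\ \text{ in }\R^n,&&p=\tfrac{n+2}{n-2}.\tag{H}
\end{align}
The bubbles are $U_{\mu,\xi}(x)=c_0\mu^\alpha\,\Pi_\mu(x-\xi)^{-\alpha}$, where
\begin{align*}
&\Pi_\mu(x)=|x+\mu e_n|^2,&&c_0=(n-2)^\alpha,&&\xi\in\partial\R^n_+&&\text{for (B)},\\
&\Pi_\mu(x)=|x|^2+\mu^2,&&c_0=(n(n-2))^{\alpha/2},&&\xi\in\R^n&&\text{for (H)}.
\end{align*}
The profile $\kappa$ is the constant $(p-1)^{-1/(p-1)}$ for (H). For (B) it is the positive function of $y_n$ given in Section \ref{sec:prof}.

\begin{theorem}\label{thm2}
Let $n\in\{4,5\}$, let $u$ solve {\rm(B)} or {\rm(H)}, and let $q$ be a blow-up point at the time $T<\infty$. Assume that $u$ is bounded below in a neighborhood of $(q,T)$. Then exactly one of the alternatives {\rm(i)}, {\rm(ii)} of Theorem \ref{thm1} holds, with $|u|\le C(T-t)^{-\alpha/2}$ and $(T-t)^{\alpha/2}u(q+\sqrt{T-t}\,y,t)\to\kappa$ in {\rm(i)}. For {\rm(B)}, the point $q$ lies on the boundary.
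\end{theorem}

If $F(u)=|u|^p$, the lower bound is automatic by the minimum principle. So Theorem \ref{thm1} is a special case. If $F$ is odd, then $-u$ is also a solution, and any singularity other than $\pm$(i) and $\pm$(ii) must be unbounded both above and below.

Recall that the blow-up is of Type I if $(T-t)^{\alpha/2}\|u(t)\|_\infty$ stays bounded, and of Type II otherwise.

\begin{cor}\label{cor1}
Let $u$ be bounded below, let $u(x,0)\to0$ as $|x|\to\infty$, and let $u$ blow up at $T<\infty$. Then there are finitely many blow-up points of kind {\rm(ii)}, and the blow-up is of Type II if and only if there is at least one. If there are none of kind {\rm(i)}, then
$$u(\cdot,t)=\sum_{j=1}^kU_{\mu_j(t),\xi_j(t)}+u_*+o(1)\quad\text{in }H^1_\loc,$$
where the $\xi_j(t)$ converge to distinct points.
\end{cor}

\begin{cor}\label{cor2}
Let $u$ be any solution of {\rm(B)} or {\rm(H)} with $n\in\{4,5\}$. Suppose that $u(\cdot,t)-\sum_{j=1}^kU_{\mu_j(t),\xi_j(t)}$ converges in $H^1(B_\varrho(q))$ as $t\nearrow T<\infty$, where $k\ge1$, $\mu_j\to0$ and $\xi_j\to q$. Then $k=1$.
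\end{cor}

Type II blow-up for (H) in dimensions $3\le n\le6$ was predicted by Filippas, Herrero and Vel\'azquez \cite{FHV}. It was constructed for $n=4$ in \cite{Sch,dPMWZ} and for $n=5$ in \cite{dPMW,Ha5}. For (B) the constructions are \cite{FWZ} for $n=4$ and \cite{WYZZ} for $n=5$. All these solutions have one bubble at each singular point. In dimension six, Harada \cite{Ha6} found a bubble on top of a Type I profile. For subcritical boundary exponents, positive solutions blow up at the Type I rate \cite{Qu}.

Concerning rigidity for (H), Matano and Merle \cite{MM} excluded Type II blow-up for nonnegative radial solutions. For $n\ge7$ it was excluded near the ground state by Collot, Merle and Rapha\"el \cite{CMR}, for nonnegative solutions by Wang and Wei \cite{WW}, and for all solutions by Miura, Takahashi and Zhou \cite{MTZ}. Aryan \cite{Ar} proved a bubble decomposition in continuous time for nonradial solutions which are bounded in $\dot H^1$, with no restriction on the number of bubbles at a point. Kim and Merle \cite{KM} studied non-colliding nonradial bubbles for $n\ge7$.

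The result closest to ours is due to T.~Kim \cite{TK}. He proved that a \emph{radial} solution of (H) which is \emph{bounded in $\dot H^1$} has at most one bubble if $n=3,4,5$, whatever the signs. Theorem \ref{thm2} assumes a one-sided bound, but neither symmetry nor an energy bound. In particular it has to deal with collisions and with bubbles on a Type I profile, which do not arise in \cite{TK}. We do not determine the rate $\mu(t)$, and we do not treat $n=3$.

The first part of the proof is a tangent flow analysis based on the Giga--Kohn energy \cite{GK1,GK2}. For (H) this is close to \cite{WW,MTZ}, from which we also take the use of the energy gap between $\kappa$ and the bubble. It shows that near $q$ the solution is a self-similar profile plus a fixed number $k$ of bubbles, at all late times.

The new ingredient is the virial inequality of Proposition \ref{virial}. We test the equation against the scaling mode of each bubble, with a tail chosen so that the background enters with a definite sign. Convexity of $|u|^p$ gives the interactions the same sign. The error made at a bubble which contains a smaller one is paid for by the positive term of the smaller one. After summation we obtain an inequality which holds for every arrangement of the $k$ bubbles, and which involves the time derivative only through $\|u_t\|_{L^2}^2$. A corrected modulation functional of a related form is used in \cite{TK} for concentric bubbles. Finally we control the motion of the bubbles through a moment of the energy, as is done for vortices in \cite{JS}.

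Section \ref{sec:formal} gives a formal computation. Sections \ref{sec:basic}--\ref{sec:dec} prove the bubble decomposition. Section \ref{sec:lin} contains the linear theory and Section \ref{sec:vir} the virial inequality. The main results are proved in Section \ref{sec:proof}.

\medskip
{\bf Notations.}
\begin{enumerate}
\item For (B) let $\Omega=\R^n_+$ and $\Sigma=\partial\Omega$. For (H) let $\Omega=\Sigma=\R^n$. Put $N=\dim\Sigma$, so that $p+1=N/\alpha$. Both problems read
\begin{equation}\label{weak}
\int_\Omega(u_t\varphi+\nabla u\cdot\nabla\varphi)=\int_\Sigma F(u)\varphi .
\end{equation}
\item $B_r(a)$ and $\Sigma_r(a)$ are the intersections of a ball with $\Omega$ and $\Sigma$. The projection of $y$ onto $\Sigma$ is $y'$, and $\nabla'$ is the gradient along $\Sigma$. Test functions need not vanish on $\partial\Omega$.
\item $U=U_{1,0}$, $\ S=\int_\Omega|\nabla U|^2=\int_\Sigma U^{p+1}$, $\ G(u)=\frac{uF(u)}{p+1}$, $\ c_p=\frac12-\frac1{p+1}$, $\ 2^*=\frac{2n}{n-2}$.
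\item For several bubbles we write $U_j=U_{\mu_j,\xi_j}$ and $\delta_{ij}=\mu_i+\mu_j+|\xi_i-\xi_j|$. They are \emph{separated} if $\mu_i\mu_j/\delta_{ij}^2\to0$ for $i\ne j$.
\item $f\lesssim g$ means $f\le Cg$, and $f\asymp g$ means $f\lesssim g\lesssim f$.
\end{enumerate}

\section{Formal derivation of the collision law}\label{sec:formal}

This section is heuristic and is not used in the proofs. Take two bubbles of scale $\mu$ at distance $d$, on a background which is bounded below. Each bubble feels a field of size $\mu^\alpha d^{2-n}$ from the other, and a positive field makes a bubble expand. So the pair can keep concentrating only if $\mu^\alpha\lesssim d^{n-2}$. The bubbles attract each other with speed about $\mu^{n-2}d^{1-n}$. Hence
$$|\dot d|\lesssim d^{\,n-3}.$$
This would allow a collision in finite time for $n=3$, and forbids one for $n\ge4$. Dimension four is borderline. There our argument loses one logarithm, and $|\dot d|\lesssim d\log(1/d)$ still prevents a collision.

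\section{Self-similar variables and basic estimates}\label{sec:basic}

Constants in Sections \ref{sec:basic}--\ref{sec:dec} may depend on $u$. Testing \eqref{weak} with $\phi u_t$ gives
\begin{equation}\label{locen}
\frac d{dt}\Big(\int_\Omega\tfrac12|\nabla u|^2\phi-\int_\Sigma G(u)\phi\Big)=-\int_\Omega u_t^2\phi-\int_\Omega u_t\nabla u\cdot\nabla\phi .
\end{equation}
For $e$ tangent to $\Sigma$, testing with $\chi\partial_eu$ gives
\begin{equation}\label{stress}
\int_\Omega u_t\,\chi\,\partial_eu=\int_\Omega\big(\tfrac12|\nabla u|^2\partial_e\chi-\partial_eu\,\nabla u\cdot\nabla\chi\big)-\int_\Sigma G(u)\partial_e\chi .
\end{equation}

For $z=(a,t_0)\in\Sigma\times[T/2,T]$ and $0<r\le r_0:=\sqrt T/2$, set
$$w_z(y,s)=r^\alpha u(a+ry,t_0-r^2),\qquad s=-2\log r .$$
Let $\rho=e^{-|y|^2/4}$ and $\af(w,\varphi)=\int_\Omega(\nabla w\cdot\nabla\varphi+\frac\alpha2w\varphi)\rho$. Then $w=w_z$ satisfies
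\begin{equation}\label{weq}
\int_\Omega w_s\varphi\rho+\af(w,\varphi)=\int_\Sigma F(w)\varphi\rho .
\end{equation}
Put $I=\int_\Omega w^2\rho$ and $E=\frac12\af(w,w)-\int_\Sigma G(w)\rho$. We also write $E=E_z(r)$. As in \cite{GK2},
\begin{equation}\label{GK}
\begin{gathered}
E'=-\|w_s\|^2_{L^2_\rho},\\
\tfrac12I'=-(p+1)E+\tfrac{p-1}2\af(w,w)=-2E+2c_p\int_\Sigma wF(w)\rho .
\end{gathered}
\end{equation}
In all cases $0\le|w|^{p+1}-wF(w)\lesssim r^N$, since $u$ is bounded below when $F=|u|^p$.

\begin{lemma}\label{bounds}
Uniformly in $z$ and $r$,
\begin{gather}
0\le I\lesssim E\lesssim1,\qquad \af(w,w)+\int_\Sigma|w|^{p+1}\rho\lesssim1+\|w_s\|_{L^2_\rho},\label{b1}\\
\int_s^{s+1}\Big[\int_\Omega\frac{(|\nabla w|^2+w^2)\rho(y-y')}{(1+|y'|)^{N+1}}+\int_\Sigma\frac{|w|^{p+1}}{(1+|y|)^{N+1}}\Big]\lesssim1,\label{b2}
\end{gather}
and, for $r\le r_0/2$,
\begin{equation}\label{morrey}
\int_{t_0-4r^2}^{t_0-r^2}\Big[\int_{B_r(a)}\big(|\nabla u|^2+r^{-2}u^2+r^2u_t^2\big)+\int_{\Sigma_r(a)}|u|^{p+1}\Big]dt\lesssim r^2 .
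\end{equation}
For {\rm(B)} we also have
\begin{equation}\label{interior}
|u(x,t)|\lesssim1+x_n^{-\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
We have $E_z(r)\le E_z(r_0)\lesssim1$, since $u$ and $\nabla u$ are bounded for $T/4\le t\le3T/4$. To bound $I$ we use the concavity method of \cite{Le}. Let $c=(p-1)\alpha/4$, and suppose $cI(s_0)>(p+1)E(s_0)$. By \eqref{GK},
$$\tfrac12I'\ge cI-(p+1)E(s_0)+(p+1)\int_{s_0}^s\|w_s\|_{L^2_\rho}^2 .$$
So $I$ increases to infinity. By Cauchy--Schwarz, $J=\int_{s_0}^sI$ satisfies $JJ''\ge\frac{p+1}2(J'-I(s_0))^2$. A small negative power of $J$ is then eventually concave, decreasing and positive, which is impossible. Hence $cI\le(p+1)E$. The rest of \eqref{b1} follows from \eqref{GK}.

Since $\int\|w_s\|^2_{L^2_\rho}ds\lesssim1$, the left side of the last inequality in \eqref{b1} has bounded integral over unit intervals. This gives \eqref{morrey}. Applying the same bound at the centers $a+rb$, $b\in\Sigma$, and integrating against $(1+|b|)^{-N-1}db$ gives \eqref{b2}.

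For (B) and $t\ge T/2$, use Duhamel's formula with the Neumann heat kernel, starting at time $t-r_0^2$. By \eqref{morrey} and H\"older's inequality, the times in $(t-4r^2,t-r^2)$ contribute at most $Cr^{-\alpha}e^{-cx_n^2/r^2}$. Summing over dyadic $r$ gives \eqref{interior}.
\end{proof}

The next lemma is an $\eps$-regularity criterion of the usual kind, cf.\ \cite{CDZ}.

\begin{lemma}\label{epsreg}
There are $\eps_0,R_0,C>0$ with the following property. Let $a\in\Sigma$, $t_0\in[3T/4,T]$, let $r$ be small, and put $v(x,t)=r^\alpha u(a+rx,t_0+r^2t)$. If
$$\int_{-20}^{-1}\Big(\int_{B_{R_0}}v^2+\int_{\Sigma_{R_0}}|v|^{p+1}\Big)dt\le\eps_0,$$
then $|v|\le C$ in $B_1\times[-1,0)$.
\end{lemma}

\begin{proof}
We work in the variables of $v$. Let $z\in\Sigma_2\times[-4,0]$. Integrate the last identity in \eqref{GK} against a bump function supported where the radius lies in $[2,4]$. This bounds $E_z(2)$ by a constant times the integral of $I+\int_\Sigma|w_z|^{p+1}\rho$ over these radii. The region $|x|\le R_0$ contributes $O(\eps_0)$. The remaining part is small for large $R_0$, by \eqref{b2} and the inequality $\int_\Omega|y|^2w^2\rho\lesssim\af(w,w)$. By monotonicity and \eqref{b1}, we can therefore make $I$ as small as we wish, for all such $z$ and all radii at most $2$.

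Fix $t_*<0$, and let $(x_1,t_1)$ maximize $\min(2-|x|,\sqrt{t+4})^\alpha|v|$ over $\overline{B_2}\times[-4,t_*]$. Suppose the maximum is large, and put $\lambda=|v(x_1,t_1)|^{-1/\alpha}$. Then $|v|\le2^\alpha\lambda^{-\alpha}$ in a backward cylinder of radius $\lambda$ at $(x_1,t_1)$. By parabolic H\"older estimates, $|v|\ge\lambda^{-\alpha}/2$ in the cylinder of radius $c\lambda$. Also $|x_1-x_1'|\lesssim\lambda$ by \eqref{interior}. So $I\gtrsim1$ at the base point $(x_1',t_1)$ and the radius $c\lambda$, a contradiction.
\end{proof}

\section{The self-similar profiles}\label{sec:prof}

For (H), put $\phi_j\equiv1$ and $\lambda_j=\frac{\alpha+j}2$. For (B), let $\phi_j(y_n)$ be the multiple of $\int_0^\infty\sigma^{\alpha+j-1}e^{-\sigma^2-\sigma y_n}d\sigma$ with $\phi_j(0)=1$. It solves $\phi''-\frac{y_n}2\phi'=\frac{\alpha+j}2\phi$, and up to a factor it is the only solution in $L^2(e^{-y_n^2/4}dy_n)$. Put $\lambda_j=-\phi_j'(0)=\Gamma(\frac{\alpha+j+1}2)/\Gamma(\frac{\alpha+j}2)$. In both cases
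\begin{equation}\label{ratio}
\frac{\lambda_{j+2}}{\lambda_j}=\frac{j+N-\alpha}{j+\alpha},\qquad\text{and we set}\qquad\kappa=\lambda_0^{1/(p-1)}\phi_0 .
\end{equation}

For bounded solutions of (H) the following is a theorem of Giga and Kohn \cite{GK1}; for (B) compare \cite{CF}. Our profiles are not known to be bounded, so we give a proof.

\begin{lemma}\label{profile}
Let $W\ge0$ be a stationary weak solution of \eqref{weq} with
$$\int_\Omega(1+|y'|^2)(|\nabla W|^2+W^2)\rho+\int_\Sigma(1+|y|^2)W^{p+1}\rho<\infty .$$
Then $W=0$ or $W=\kappa$.
\end{lemma}

\begin{proof}
The function $W$ is of class $C^2$ by \cite{BK,Ch}. Let $\psi=\frac12|y'|^2-N$ and
$$\mathcal P(W)=(p+1)\,\af(W,y'\cdot\nabla W)-\af(W,\psi W).$$
Integration by parts gives
$$\mathcal P(W)=\int_\Omega\Big[(p+1)|\nabla'W|^2+\tfrac{p-1}2\psi\big(|\nabla W|^2+\tfrac\alpha2W^2\big)-Wy'\cdot\nabla W\Big]\rho .$$
So $\mathcal P$ is continuous in the weighted $H^1$ norm of the hypothesis. Testing the equation with cut-off versions of $y'\cdot\nabla W$ and $\psi W$ yields $\mathcal P(W)=0$.

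Let $\mathcal H_j\subset L^2_\rho(\Sigma)$ be the space of Hermite polynomials of degree $j$. It is the eigenspace of $\mathsf N=y\cdot\nabla-2\Delta$ on $\Sigma$ with eigenvalue $j$. Separation of variables gives $W=\sum_jf_j(y')\phi_j$ with $f_j\in\mathcal H_j$, and $\af(f_j\phi_j,\varphi)=\lambda_j\langle f_j,\varphi\rangle_{L^2_\rho(\Sigma)}$. On $\Sigma$, the Laplacian maps $\mathcal H_{j+2}$ to $\mathcal H_j$, and
$$y\cdot\nabla=\mathsf N+2\Delta,\qquad\psi=2(\mathsf N+\Delta+\Delta^*),\qquad[\Delta,\Delta^*]=\mathsf N+\tfrac N2 .$$
The commutator relation gives, by induction, $\|\Delta f\|^2\le\frac14(j+2)(j+N)\|f\|^2$ on $\mathcal H_{j+2}$.

Assume first that the series converges geometrically. By \eqref{ratio}, $p\lambda_j-\lambda_{j+2}=(p-1)\frac{j\lambda_j}{j+\alpha}$. Therefore
$$\frac{\mathcal P(W)}{p-1}=\sum_jj\lambda_j\|f_j\|^2+2\sum_j\frac{j\lambda_j}{j+\alpha}\langle f_j,\Delta f_{j+2}\rangle\ge\sum_{j\ge1}\big(x_j^2-\theta_jx_jx_{j+2}\big),$$
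where $x_j^2=j\lambda_j\|f_j\|^2$ and
$$\theta_j^2=\frac{j(j+N)}{(j+\alpha)(j+N-\alpha)}<1 .$$
Hence $\mathcal P(W)\ge\frac{p-1}2\sum_{j\ge1}(1-\theta_j)x_j^2$.

In general, apply this to $e^{-\tau\mathsf N}W=\sum e^{-\tau j}f_j\phi_j$ and let $\tau\to0$. This is allowed because, by Mehler's formula and Jensen's inequality, $e^{-\tau\mathsf N}$ is strongly continuous on $L^2((1+|y'|^2)\rho)$, and it commutes with $\nabla'$ up to the factor $e^{-\tau}$. We conclude that $f_j=0$ for $j\ge1$. Then $\lambda_0f_0=f_0^p$.
\end{proof}

We shall need the energy gap
\begin{equation}\label{gap}
0<S_\kappa:=\int_\Sigma\kappa^{p+1}\rho<S .
\end{equation}
Indeed $S_\kappa=\lambda_0^{(p+1)/(p-1)}(4\pi)^{N/2}\le((n-2)\pi)^{N/2}$. For (B) we used here $\lambda_0^2\le\lambda_0\lambda_1=\alpha/2$. For $n=4,5$, the values of $S$ are $2\pi^2$, $\frac{27}2\pi^2$ for (B), and $\frac{32}3\pi^2$, $\frac{15^{5/2}}{32}\pi^3$ for (H). Each exceeds the corresponding bound.

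\section{Bubble decomposition at all times}\label{sec:dec}

From now on $q$ is as in Theorem \ref{thm2}. By \eqref{interior}, $q\in\Sigma$. Fix $M>0$ with $u\ge-M$ near $(q,T)$.

We use two known facts. First, every nonzero nonnegative stationary solution of \eqref{weak} in $\dot H^1$ is a bubble \cite{CGS,LZ}. The second is G\'erard's theorem \cite{Ge}. A bounded sequence in $\dot H^1(\R^n)$ has a subsequence which is a sum of $J$ rescaled and translated profiles with separated parameters, plus a remainder. The $L^{2^*}$ norm of the remainder tends to zero in the limit along the sequence followed by $J\to\infty$. The profiles are weak limits of the corresponding rescalings, and the sum of their Dirichlet energies is finite.

\begin{prop}\label{window}
Let $z_m\to(q,T)$ and $s_m\to\infty$. Suppose that $w_m(y,s)=w_{z_m}(y,s_m+s)$ satisfies
\begin{equation}\label{nodiss}
\int_{-K}^K\|\partial_sw_m\|^2_{L^2_\rho}\,ds\to0\quad\text{for every }K.
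\end{equation}
Then along a subsequence there are $W\in\{0,\kappa\}$ and an integer $k\ge0$ such that:
\begin{enumerate}
\item[(a)] $(w_m,\nabla w_m)\to(W,\nabla W)$ locally uniformly in $(\overline\Omega\setminus\{0\})\times\R$;
\item[(b)] for every bounded sequence $\sigma_m$ there are $k$ separated bubbles, with $\mu_j\to0$ and $\xi_j\to0$, such that $w_m(\sigma_m)-W-\sum_jU_j\to0$ in $H^1_\loc(\overline\Omega)$;
\item[(c)] $E[w_m(0)]\to c_p\big(\int_\Sigma W^{p+1}\rho+kS\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\|\partial_sw_m(s)\|_{L^2_\rho}\to0$ for almost every $s$. Call such $s$ \emph{good}. At a good time, $w_m(s)$ is bounded in $H^1_\rho$ by \eqref{b1}. So a subsequence converges in $L^2_\rho$ to a stationary weak solution $W$. By \eqref{nodiss}, $w_m(s)\to W$ in $L^2_\rho$, locally uniformly in $s$. Since $w_m\ge-o(1)$ on compact sets, $W\ge0$. By \eqref{b2} and Lemma \ref{profile}, $W\in\{0,\kappa\}$.

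\emph{Step 1. All profiles are bubbles.} Let $\sigma_m$ and $y_m$ be bounded and $\lambda_m\to0$. Put
$$V_m(y,\tau)=\lambda_m^\alpha w_m(y_m+\lambda_my,\sigma_m+\lambda_m^2\tau),\qquad|\tau|\le1,$$
and suppose that $V_m(\cdot,0)\rightharpoonup V\neq0$ in $H^1_\loc$, with $V\in\dot H^1$. The integral of $|\partial_\tau V_m|^2$ is scale invariant, so it tends to zero on bounded sets. Hence $V_m(\tau)\to V$ in $L^2_\loc$, uniformly in $\tau$. The lower order terms of \eqref{weq} disappear in the limit.

If $\operatorname{dist}(y_m,\Sigma)/\lambda_m\to\infty$, then $V$ is harmonic in $\R^n$, hence zero. So we may take $y_m\in\Sigma$. By \eqref{morrey}, $V_m$ is locally bounded in $L^2_\tau H^1_y$ and in $L^{p+1}(\Sigma\times(-1,1))$. By interpolation it converges locally in $L^p(\Sigma\times(-1,1))$. Thus $V$ is a nonnegative stationary solution of \eqref{weak}, that is, a bubble.

\emph{Step 2. Decomposition of bounded time slices.} Suppose that $w_m(\sigma_m)$ is bounded in $H^1_\loc$. Apply G\'erard's theorem to $w_m(\sigma_m)-W$, cut off and, for (B), evenly extended. Each bubble has energy $S$, so finitely many profiles concentrate in a given ball $B_R$. Along a subsequence,
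$$w_m(\sigma_m)=W+\sum_{j=1}^JU_j+e_m\quad\text{in }B_R,$$
with separated bubbles, $\mu_j\to0$, $\xi_j\to y_j$, and $e_m\to0$ in $L^{2^*}(B_R)$. Then also $e_m\to0$ in $L^{p+1}_\loc(\Sigma_R)$; for (B) this follows from $\int_\Sigma|e|^{p+1}\lesssim\|e\|_{L^{2^*}}^p\|\nabla e\|_{L^2}$. As measures in $\{|y|<R\}$,
\begin{equation}\label{meas}
\begin{aligned}
|\nabla w_m|^2-|\nabla e_m|^2&\rightharpoonup|\nabla W|^2+S\sum\delta_{y_j}&&\text{on }\overline\Omega,\\
|w_m|^{p+1}&\rightharpoonup W^{p+1}+S\sum\delta_{y_j}&&\text{on }\Sigma.
\end{aligned}
\end{equation}

Now let $\sigma_m=s$ be good. Test the equation with $\chi w_m$ and subtract the same identity for $W$. By \eqref{meas}, $\nabla e_m\to0$ in $L^2_\loc$. Next apply \eqref{stress} to $w_m$, with $u_t$ replaced by $\partial_sw_m+\frac12(y\cdot\nabla w_m+\alpha w_m)$. Take $e=y_j$, and $\chi$ equal to $1$ near $y_j$ and supported away from the other concentration points. Subtract the identity for $W$ and pass to the limit. What remains is a positive multiple of $\int_\Omega|y_j\cdot\nabla U|^2$, which must vanish. So $y_j=0$.

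\emph{Step 3. Proof of {\rm(a)}.} Let $\mathcal K\subset\Sigma\setminus\{0\}$ be compact. By Step 2, $\int_{\mathcal K}|w_m(s)-W|^{p+1}\to0$ for every good $s$. This integral is at most $C(1+\|\partial_sw_m(s)\|_{L^2_\rho})$, so it tends to zero in $L^1_\loc(ds)$. Since $W$ is bounded, Lemma \ref{epsreg} applies at a small fixed scale near every point of $(\Sigma\setminus\{0\})\times\R$, for large $m$. Together with \eqref{interior} and parabolic estimates, this proves (a).

\emph{Step 4. Proof of {\rm(b)}.} Let $\chi$ be a cut-off function equal to $1$ on $B_1$. Let $E_\chi$ be the energy $E$ with $\rho$ replaced by $\chi\rho$. Then
$$E_\chi'=-\int_\Omega w_s^2\chi\rho-\int_\Omega w_s\nabla w\cdot\nabla\chi\,\rho ,$$
so the oscillation of $E_\chi[w_m]$ on bounded intervals tends to zero. Put
$$P_m(s)=\int_{\Sigma_1}\big(|w_m(s)|^{p+1}-W^{p+1}\big).$$
If $P_m(\sigma_m)$ is bounded, then so is $w_m(\sigma_m)$ in $H^1_\loc$, by (a) and the bound on $E_\chi$. Step 2 then gives, along a subsequence,
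\begin{equation}\label{quant}
P_m(\sigma_m)\to JS,\qquad E_\chi[w_m(\sigma_m)]=E_\chi[W]+c_pJS+\tfrac12\int_\Omega|\nabla e_m|^2\chi\rho+o(1).
\end{equation}
Fix a good time, and a subsequence along which $J=k$ at that time. By \eqref{quant}, $P_m$ cannot take the values $(k\pm\frac12)S$ on a given bounded interval when $m$ is large. As $P_m$ is continuous, it stays between these values. So $J=k$ for every $\sigma_m$. Comparing the second formula in \eqref{quant} with its value at the good time gives $\nabla e_m\to0$. This proves (b).

Finally, integrate the last identity in \eqref{GK} over $0\le s\le1$. Using (b) on compact sets and \eqref{b2} for the tails, we obtain (c).
\end{proof}

Take $z_m=(q,T)$. Then \eqref{nodiss} holds for every sequence $s_m\to\infty$, and $E$ has a limit. By (c) and \eqref{gap}, this limit determines both $W$ and $k$. So (a) and (b) hold for $w_{(q,T)}(s)$ as $s\to\infty$, with one pair $(W,k)$. We call it the \emph{state} of $q$. In the original variables the bubbles satisfy
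\begin{equation}\label{param}
\mu_j+|\xi_j-q|=o(\sqrt{T-t}),\qquad\mu_i\mu_j/\delta_{ij}^2\to0\quad(i\ne j).
\end{equation}

\section{The linear theory near one bubble}\label{sec:lin}

Let $Z_0=\alpha U+y\cdot\nabla U$ and $Z_i=\partial_iU$ for $1\le i\le N$. Fix a smooth radial $\chi_0\ge0$, $\chi_0\not\equiv0$, supported in $B_1$. We say that $g$ is \emph{orthogonal at $(\mu,\xi)$} if
$$\int_\Omega g(\xi+\mu y)Z_i(y)\chi_0(y)\,dy=0,\qquad i=0,\dots,N.$$

\begin{lemma}\label{modul}
For $t$ near $T$, the parameters in \eqref{param} can be chosen of class $C^1$, so that
\begin{equation}\label{orth}
u-U_j\ \text{is orthogonal at }(\mu_j,\xi_j),\qquad|\dot\mu_j|+|\dot\xi_j|\le C_n\|u_t\|_{L^2(B_{\mu_j}(\xi_j))}.
\end{equation}
\end{lemma}

\begin{proof}
By separation, $\mu_j^\alpha u(\xi_j+\mu_jy,t)\to U$ in $L^2_\loc$. Consider the functions $\int(\mu^\alpha u(\xi+\mu y)-U)Z_i\chi_0$. Their derivative in $(\log\mu,\xi/\mu_j)$, near $(\mu_j,\xi_j)$, is close to the invertible matrix $\int Z_iZ_l\chi_0$. The implicit function theorem gives a unique nearby zero, locally $C^1$ in $t$. Any two decompositions of $u(t)$ as in Proposition \ref{window}(b) have nearby parameters, up to order. So these local branches fit together to form $k$ curves. Differentiating the orthogonality conditions in $t$ gives the bound.
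\end{proof}

The linearized operator at $U_{\mu,\xi}$ has the bilinear form
$$\mathcal B_{\mu,\xi}(g,\varphi)=\int_\Omega\nabla g\cdot\nabla\varphi-p\int_\Sigma U_{\mu,\xi}^{p-1}g\varphi .$$

\begin{lemma}\label{green}
Let $g\in H^1(\Omega)$ have bounded support and be orthogonal at $(\mu,\xi)$. Suppose that $\mathcal B_{\mu,\xi}(g,\varphi)=\int\varphi\,d\nu$ for a finite measure $\nu$ and all test functions $\varphi$. Then, with $C$ depending only on $n$,
$$|g(x)|\le C\int|x-y|^{2-n}\,d|\nu|(y)\quad\text{for a.e. }x.$$
\end{lemma}

\begin{proof}
By scaling, let $(\mu,\xi)=(1,0)$. Let $\Phi$ be the standard conformal map of $\Omega$ onto the unit ball for (B), and onto the punctured unit sphere for (H). Its conformal factor is $\vartheta=2/\Pi_1$, and $|\Phi(x)-\Phi(y)|^2=\vartheta(x)\vartheta(y)|x-y|^2$. The function $(g\vartheta^{-\alpha})\circ\Phi^{-1}$ solves a self-adjoint problem with data $\Phi_*(\vartheta^\alpha\nu)$. For (B) the operator is $-\Delta$ with the boundary operator $\partial_r-1$. For (H) it is $-\Delta_{\mathbb S^n}-n$. In both cases the kernel is spanned by the coordinate functions, which correspond to the $Z_i$.

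The generalized Green function of such a problem is bounded by a constant times the distance to the power $2-n$. Pulling back, we get $g=h+\sum c_iZ_i$, where $h$ satisfies the claimed bound. By orthogonality,
$$|c_i|\lesssim\int_{B_1}|h|\lesssim\int(1+|y|)^{2-n}d|\nu|(y).$$
It remains to note that $|Z_i(x)|\lesssim(1+|x|)^{2-n}$ and $|x-y|\le(1+|x|)(1+|y|)$.
\end{proof}

\begin{lemma}\label{local}
There is $\eps_*=\eps_*(n)>0$ with the following property. Let $\mathcal O'\Subset\mathcal O$ be concentric balls or annuli centered on $\Sigma$. Let $V$ be zero or a bubble, with $V\le K$ in $\mathcal O$. If $u$ satisfies \eqref{weak} in $\mathcal O$ and $g=u-V$ has $\|g\|_{L^{p+1}(\Sigma\cap\mathcal O)}\le\eps_*$, then
$$\|g\|_{H^1(\Omega\cap\mathcal O')}\le C(\mathcal O,\mathcal O',K)\big(\|g\|_{L^1(\Omega\cap\mathcal O)}+\|u_t\|_{L^2(\Omega\cap\mathcal O)}\big).$$
\end{lemma}

\begin{proof}
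We have $|F(u)-F(V)|\lesssim(K^{p-1}+|g|^{p-1})|g|$. Test the equation for $g$ with $\chi^8g$, where $\chi$ is a cut-off function. The Sobolev or trace inequality absorbs the term with $|g|^{p-1}$, and we get $\|\nabla(\chi^4g)\|_{L^2}\lesssim\|\chi^3g\|_{L^2}+\|u_t\|_{L^2}$. Now use $\|\chi^3g\|_{L^2}\le\|\chi^4g\|_{L^{2^*}}^{n/(n+2)}\|g\|_{L^1}^{2/(n+2)}$ and Young's inequality.
\end{proof}

\section{The virial inequality for a cluster}\label{sec:vir}

Let $u$ solve \eqref{weak} in $B_2\times J$, where $J$ is an interval. We call $u$ an \emph{$\eps$-cluster of $k$ bubbles} if there are a constant $M\in(0,\eps]$ and $C^1$ parameters satisfying \eqref{orth}, such that on $J$
\begin{equation}\label{cluster}
u\ge-M,\quad\mu_j+|\xi_j|\le\eps,\quad\mu_i\mu_j\le\eps\delta_{ij}^2\ \ (i\ne j),\quad\Big\|u-\sum_{j=1}^kU_j\Big\|_{H^1(B_2)}\le\eps .
\end{equation}
In this section, constants depend only on $n$ and $k$, and $o(1)$ refers to $\eps\to0$. Put
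$$v=u+M\ge0,\qquad A=\int_{B_{1/2}}v,\qquad\D=\|u_t\|_{L^2(B_2)},\qquad\mm=\max_j\mu_j^\alpha .$$

\begin{prop}\label{virial}
For each $k\ge1$ there is $\eps>0$ such that every $\eps$-cluster of $k$ bubbles admits functions $Y(t)$ and $H(t)$ with
\begin{gather}
\dot Y\ge\tfrac14H-C(M+\mm+\D^2),\label{v1}\\
A\lesssim H,\qquad A\lesssim Y\lesssim1 .\label{v2}
\end{gather}
The function $Y$ tends to zero when $M+\mm+\|u-\sum U_j\|_{H^1(B_2)}\to0$. If $k\ge2$, then moreover $\mm\lesssim H$ and
\begin{gather}
\dot Y\ge\tfrac18H-C(M+\D^2),\label{v3}\\
cA^2\le\frac d{dt}Y^2+C\D^2+CM^{2/\alpha}\log\frac1M .\label{v4}
\end{gather}
\end{prop}

\subsection{The test functions}

The normalized scaling mode is
$$K_\mu(x)=\frac{\mu^{1-\alpha}}{\alpha c_0}\,\partial_\mu U_{\mu,0}(x)=\frac{|x|^2-\mu^2}{\Pi_\mu(x)^{n/2}} .$$
It lies in the kernel of $\mathcal B_{\mu,0}$, it is positive for $|x|>\mu$, and $K_\mu\le K_0=|x|^{2-n}$.

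Let $\omega_0=c(1-|x|^2)_+^2$ have unit mass in $\R^n$, and put $\varphi_0=K_0-K_0*\omega_0$. By Newton's theorem, $\varphi_0$ vanishes for $|x|\ge1$, and $0<\varphi_0<K_0$ for $|x|<1$. Away from the origin, $\Delta\varphi_0=\omega$, where $\omega$ is a positive multiple of $\omega_0$. Also $\varphi_0+|\nabla\varphi_0|\lesssim\omega$ for $|x|\ge\frac14$.

Fix a radial cut-off function $0\le\chi\le1$, equal to $1$ for $|x|\le\frac13$ and to $0$ for $|x|\ge\frac12$. Define
$$\varphi_\mu=\varphi_0+\chi(K_\mu-K_0)=\chi K_\mu+\eta,\qquad\eta=\varphi_0-\chi K_0\in C^2(\R^n).$$
We have $K_\mu-K_0=O(\mu)$ in $C^1$ on the support of $\nabla\chi$, and $\omega\gtrsim1$ there. Radial functions have zero normal derivative on $\partial\Omega$. So for every $g$,
\begin{equation}\label{test}
\mathcal B_{\mu,0}(g,\varphi_\mu)=-\int_\Omega g\,\omega\,(1+O(\mu))-p\int_\Sigma U_{\mu,0}^{p-1}g\eta .
\end{equation}

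Let $\varphi_j,\omega_j,\eta_j,\chi_j$ be $\varphi_{\mu_j},\omega,\eta,\chi$ centered at $\xi_j$, and let $d_j=\mu_j+|x-\xi_j|$. Let $\psi_j$ equal $\mu_j^{2-n}$ on $B_{2\mu_j}(\xi_j)$ and $\varphi_j$ elsewhere. Then
$$\psi_j\ge0,\qquad|\varphi_j|+|\eta_j|\lesssim\psi_j,\qquad\psi_j\asymp d_j^{2-n}\ \text{ on }B_{3/4}(\xi_j).$$
Put
$$g_j=u-U_j,\qquad Q_j=|u|^p-U_j^p-pU_j^{p-1}g_j\ge0 .$$
The sign of $Q_j$ comes from convexity. Note that $g_j$ contains all the other bubbles. Since $F(u)=|u|^p+O(M)$,
\begin{equation}\label{geq}
\mathcal B_{\mu_j,\xi_j}(g_j,\varphi)=-\int_\Omega u_t\varphi+\int_\Sigma(Q_j+O(M))\varphi .
\end{equation}
Finally, define
\begin{gather*}
H_j=\int_\Omega v\omega_j+\int_\Sigma Q_j\psi_j,\qquad Y_j=\int_\Omega(v-U_j)\varphi_j+b(\mu_j),\\
b(\mu)=\int_0^\mu\int_\Omega\partial_\lambda U_{\lambda,0}\,\varphi_\lambda\,dx\,d\lambda,
\end{gather*}
and $H=\sum H_j$, $Y=\sum Y_j$, $\Theta_j=H_j+M+\mm$. Clearly $A\lesssim H$. Let $a_0$ be the area of $\Omega\cap\{|x|=1\}$. Direct integration gives, for some $c_1>0$,
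\begin{equation}\label{basym}
b(\mu)=c_0a_0\,\mu\log\tfrac1\mu+O(\mu)\quad(n=4),\qquad b(\mu)=(c_1+o(1))\mu^{1/2}\quad(n=5).
\end{equation}

\subsection{Estimates of the remainders}

By the \emph{frame} of bubble $j$ we mean the rescaling $f\mapsto\hat f(y)=\mu_j^\alpha f(\xi_j+\mu_jy)$. By \eqref{cluster}, for each fixed $R$,
\begin{equation}\label{frame}
\hat g_j=o(1)\ \text{ and }\ \hat U_i=o(1)\ \ (i\ne j)\qquad\text{in }L^2(B_R)\text{ and in }L^p(\Sigma_R).
\end{equation}

\begin{lemma}\label{inter}
For $i\ne j$ we have $H_i\gtrsim\mu_j^\alpha\delta_{ij}^{2-n}$.
\end{lemma}

\begin{proof}
By \eqref{frame}, $\int_{\Sigma_{\mu_j}(\xi_j)}Q_i=\mu_j^\alpha\big(\int_{\Sigma_1}U^p+o(1)\big)$. On this set $d_i\le\delta_{ij}$, so $\psi_i\gtrsim\delta_{ij}^{2-n}$.
\end{proof}

\begin{lemma}\label{pot}
We have
\begin{align}
\Xi_j:=\int_{B_{1/4}(\xi_j)}|v-U_j|\,d_j^{1-n}+\int_\Omega|v-U_j|\,\omega_j&\lesssim\D+\min(\Theta_j,\Theta_j^{1/2}),\label{p1}\\
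\|\hat g_j\|_{L^1(B_4)}&\lesssim\mu_j^\alpha\Theta_j+\mu_j^{\alpha/2}\D .\label{p2}
\end{align}
\end{lemma}

\begin{proof}
Put $a_j=\int_\Omega v\omega_j+M+\mm$, so that $a_j\lesssim\min(1,\Theta_j)$. The $L^1$ norm of $g_j$ on $B_{3/4}(\xi_j)$ is $O(a_j)$. By Lemma \ref{local}, its $H^1$ norm on the support of $\nabla\chi_j$ is $O(a_j+\D)$. Apply Lemma \ref{green} to $\chi_jg_j$, using \eqref{geq}. For $x\in B_{1/4}(\xi_j)$ we get
\begin{equation}\label{pointwise}
|g_j(x)|\lesssim\int_{B_{1/2}(\xi_j)}\frac{|u_t(y)|}{|x-y|^{n-2}}\,dy+\int_{\Sigma_{1/2}(\xi_j)}\frac{Q_j(y)}{|x-y|^{n-2}}\,dy+a_j+\D .
\end{equation}
Now $\int_{B_1}|x-y|^{2-n}d_j(x)^{1-n}dx\lesssim d_j(y)^{3-n}$, and $d_j^{3-n}$ is bounded in $L^2(B_1)$ because $n<6$. Hence
$$\Xi_j\lesssim\D+a_j+\int_{\Sigma_{1/2}(\xi_j)}Q_j\,d_j^{3-n}.$$
The last integral is $O(H_j)$. By Cauchy--Schwarz it is also bounded by
$$CH_j^{1/2}\Big(\int_{\Sigma_{1/2}(\xi_j)}Q_j\,d_j^{4-n}\Big)^{1/2}\lesssim H_j^{1/2},$$
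since $Q_j$ is bounded in $L^{(p+1)/p}(\Sigma_1)$ and $d_j^{4-n}$ in $L^{p+1}(\Sigma_1)$. This proves \eqref{p1}.

Next, average \eqref{pointwise} over $B_{4\mu_j}(\xi_j)$. The average of $|x-y|^{2-n}$ is $O(d_j(y)^{2-n})$. The square of the $L^2(B_1)$ norm of $d_j^{2-n}$ is $O(\log\frac1{\mu_j})$ for $n=4$ and $O(\mu_j^{-1})$ for $n=5$. In both cases it is $O(\mu_j^{-\alpha})$. This gives \eqref{p2}.
\end{proof}

The function $\varphi_j$ is negative in the core of its bubble. The next lemma shows that this costs little.

\begin{lemma}\label{core}
The quantity $\gamma_j=\mu_j^{2-n}\int_{\Sigma_{2\mu_j}(\xi_j)}Q_j$ satisfies
$$\gamma_j\le o(1)(H+M+\mm)+C\D^2 .$$
\end{lemma}

\begin{proof}
In the frame of bubble $j$ we have $\mu_j^\alpha\gamma_j=\int_{\Sigma_2}\hat Q$, where $\hat Q=|U+\hat g_j|^p-U^p-pU^{p-1}\hat g_j$. There are two cases.

Suppose that $\|\hat g_j\|_{L^{p+1}(\Sigma_4)}\le\eps_*$, and put $X=\|\hat g_j\|_{L^1(B_4)}$. The rescaled time derivative has $L^2$ norm at most $\mu_j\D$. So Lemma \ref{local} gives $\|\hat g_j\|_{H^1(B_2)}\lesssim X+\mu_j\D$. On $\Sigma_2$ we have $\hat Q\lesssim\hat g_j^2+|\hat g_j|^{p+1}$. Hence
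$$\mu_j^\alpha\gamma_j\lesssim X^2+\mu_j^2\D^2 .$$
By \eqref{p2} and Young's inequality, $X^2\lesssim X\mu_j^\alpha\Theta_j+\mu_j^\alpha\D^2$. Since $X=o(1)$ by \eqref{frame}, and $\alpha<2$, the claim follows.

Suppose instead that $\|\hat g_j\|_{L^{p+1}(\Sigma_4)}>\eps_*$. By \eqref{cluster}, some other bubble has $\|\hat U_i\|_{L^{p+1}(\Sigma_4)}\ge\eps_*/(2k)$. For small $\eps$, separation forces $\mu_i\le\mu_j$ and $|\xi_i-\xi_j|\le5\mu_j$. Lemma \ref{inter} then gives $H_i\gtrsim\mu_j^{-\alpha}$. On the other hand $\mu_j^\alpha\gamma_j=o(1)$ by \eqref{frame}. So $\gamma_j\le o(1)H_i$.
\end{proof}

\subsection{Proof of Proposition \ref{virial}}

\emph{The differential inequality.} By symmetry $\int_\Omega\nabla'U_j\,\varphi_j=0$. So the definition of $b$ gives
$$\dot Y_j=\int_\Omega u_t\varphi_j+\int_\Omega(v-U_j)\partial_t\varphi_j .$$
By \eqref{orth} and \eqref{p1}, the last term is $O(\D\,\Xi_j)=O(\D^2+\D\Theta_j^{1/2})$. By \eqref{test} and \eqref{geq},
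$$\int_\Omega u_t\varphi_j=\int_\Omega g_j\omega_j(1+O(\mu_j))+p\int_\Sigma U_j^{p-1}g_j\eta_j+\int_\Sigma Q_j\varphi_j+O(M).$$
We estimate the three integrals. The first is at least $\frac12\int v\omega_j-C(M+\mm)$. For the second, note that $|g_j|^p\lesssim Q_j+U_j^p$ and $\int_\Sigma U_j^p\lesssim\mm$. By Young's inequality it is at least $-\frac12\int_\Sigma Q_j\psi_j-C\mm$. The third is at least $\int_\Sigma Q_j\psi_j-C\gamma_j$. Altogether,
$$\dot Y_j\ge\tfrac12H_j-C\big(\gamma_j+M+\mm+\D^2+\D\Theta_j^{1/2}\big).$$
Sum over $j$, and use Lemma \ref{core} and Young's inequality. For small $\eps$ this gives \eqref{v1}.

\emph{Bounds on $Y$.} Since $n<6$, the functions $\varphi_j$ are bounded in $L^{3/2}$, and $3<2^*$. So $|Y_j|\lesssim b(\mu_j)+\|v-U_j\|_{L^3(B_2)}$. This gives the upper bound in \eqref{v2} and the smallness statement.

For the lower bound, fix a large $R$ and write $\mu=\mu_j$. Then
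\begin{align*}
Y_j={}&\int_{|x-\xi_j|>R\mu}v\varphi_j+\Big[b(\mu)-\int_{|x|>R\mu}U_{\mu,0}\varphi_\mu\Big]+\int_{|x-\xi_j|<R\mu}(g_j+M)\varphi_j .
\end{align*}
The last term is $o(\mu^{2-\alpha})$ by \eqref{frame}. We have $U_{\mu,0}\varphi_\mu\le c_0\mu^\alpha|x|^{4-2n}$. So by \eqref{basym}, the bracket is at least $(c_0a_0\log R-C)\mu$ for $n=4$, and at least $(c_1/2-C/R)\mu^{1/2}$ for $n=5$. Choosing first $R$ and then $\eps$, we find
$$Y_j\ge c\mu^{2-\alpha}+\int_{|x-\xi_j|>R\mu}v\varphi_j .$$
Since $\int_{B_{R\mu}(\xi_j)}v\lesssim\mu^{n-\alpha}$, it follows that $Y_j\gtrsim A$.

\emph{The case $k\ge2$.} Lemma \ref{inter} and $\delta_{ij}\le2\eps$ give $\mm\lesssim\eps^{n-2}H$. So \eqref{v3} follows from \eqref{v1}. Multiply \eqref{v3} by $Y\ge0$, and let $C$ be the constant in \eqref{v3}.

At times when $H\ge16CM$, we get $Y\dot Y\ge\frac1{16}YH-C'\D^2$. By \eqref{v2} this implies \eqref{v4}.

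At the other times, $A+\mm+\sum\Theta_j\lesssim M$. By \eqref{p1}, $Y\lesssim\sum b(\mu_j)+M+\D$, where $\mu_j\lesssim M^{1/\alpha}$. By \eqref{basym}, $MY\lesssim M^{2/\alpha}\log\frac1M+\D^2$. Since $Y\dot Y\ge-CMY-C'\D^2$ and $A^2\lesssim M^2$, \eqref{v4} holds again.\qed

\section{Proof of the main results}\label{sec:proof}

Let $q=0$, and let $(W,k)$ be its state. The state $(0,0)$ is impossible, because Lemma \ref{epsreg} would show that $q$ is not a blow-up point. We consider the other states in turn. The alternatives (i) and (ii) exclude each other, since (ii) forces $(T-t)^{\alpha/2}\|u(t)\|_{L^\infty(B_r)}\to\infty$ for every $r>0$.

\subsection{No bubble forms on the self-similar profile}

Suppose that $W=\kappa$ and $k\ge1$. Fix a small $\theta>0$, and consider
$$\tilde u(x,t)=(\theta r)^\alpha u(\theta rx,T+\theta^2r^2t),\qquad t\in J=[-2\theta^{-2},-\theta^{-2}],$$
as $r\to0$. By Proposition \ref{window}(b), $\|\tilde u-\sum U_j\|_{H^1(B_2)}\le C\theta^\alpha+o(1)$ on $J$, and $A\ge c\theta^\alpha$. So $\tilde u$ is an $\eps$-cluster, with $M+\mm\to0$. By \eqref{morrey} and scale invariance, $\int_J\D^2\le C$, with $C$ independent of $\theta$. Integrating \eqref{v1} over $J$ and using \eqref{v2}, we get $c\,\theta^{\alpha-2}\le C+o(1)$. As $\alpha<2$, this fails for small $\theta$.

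\subsection{The state $(\kappa,0)$ gives alternative (i)}

By \eqref{gap}, there are $r_1>0$ and $E_1<c_pS$ with $E_{(q,T)}(r_1)<E_1$. By continuity and monotonicity, $E_z(r)<E_1$ for all $r\le r_1$ and all $z$ near $(q,T)$.

Suppose that the Type I bound fails in every neighborhood of $q$. Then there are $(x_m,t_m)\to(q,T)$ with $\lambda_m=|u(x_m,t_m)|^{-1/\alpha}=o(\sqrt{T-t_m})$. Put $z_m=(x_m',t_m)$. By \eqref{interior}, $|x_m-x_m'|\lesssim\lambda_m$. Since $E_{z_m}$ is monotone and bounded, we can choose $r_m$ with $\lambda_m\ll r_m\ll\sqrt{T-t_m}$ such that \eqref{nodiss} holds for $s_m=-2\log r_m$. Apply Proposition \ref{window}. As $E_1<c_pS$, there are no bubbles in this limit.

If the limit profile is $0$, Lemma \ref{epsreg} gives $|u(x_m,t_m)|\lesssim r_m^{-\alpha}$. This contradicts $\lambda_m\ll r_m$. If it is $\kappa$, then
$$\liminf_{m\to\infty}\ r_m^{-2}\int_{t_m-r_m^2}^{t_m}\int_{\Sigma_{r_m}(x_m')}|u|^{p+1}\ge c\int_0^1\tau^{-N/2}d\tau=\infty .$$
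This contradicts \eqref{morrey} with $t_0=t_m+r_m^2\le T$. So the Type I bound holds near $q$. Parabolic estimates then make the convergence to $\kappa$ locally uniform, which proves (i).

\subsection{The state $(0,k)$: isolation and finite energy}

Let $u_r(x,t)=r^\alpha u(rx,T+r^2t)$. As $r\to0$, $u_r\to0$ locally uniformly in $(\overline\Omega\setminus\{0\})\times(-\infty,0)$. Apply Lemma \ref{epsreg} with $t_0=T$, at centers $a\in\Sigma$ with $r/4\le|a|\le4r$, and at the scale $r/(8R_0)$. Together with \eqref{interior}, this bounds $u_r$ on $\{\frac13\le|x|\le3\}\times[-2,0)$. By parabolic estimates, $u_r$ and $\nabla u_r$ tend to zero uniformly on $\{\frac12\le|x|\le2\}\times[-1,0)$. Therefore
\begin{equation}\label{outer}
|x|^\alpha|u|+|x|^{\alpha+1}|\nabla u|\to0\quad\text{as }x\to0,\ \text{ uniformly for }0<T-t\le|x|^2 .
\end{equation}
In particular $q$ is an isolated blow-up point, and $u(t)$ has a limit $u_*$ in $C^1_\loc$ of a punctured neighborhood.

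Let $\zeta_r(x)=\zeta(x/r)$, where $\zeta=1$ on $B_1$ and $\zeta=0$ outside $B_2$. For $T-r^2\le t<T$ put
$$\mathcal E_r(t)=\int_\Omega\tfrac12|\nabla u|^2\zeta_r^2-\int_\Sigma G(u)\zeta_r^2,\qquad X_r(t)^2=\int_{|x|>\sqrt{T-t}}|\nabla u|^2\zeta_r^2 .$$
Below, $o(1)$ refers to $r\to0$, uniformly in $t$. The ball $B_{\sqrt{T-t}}$ contributes $c_pkS+o(1)$ to $\mathcal E_r$. Outside this ball, \eqref{outer} gives $|G(u)|\le o(1)|x|^{2\alpha-N}u^2$. Hardy's inequality, or its trace form for (B), gives
$$\int_\Sigma|x|^{2\alpha-N}(\zeta_ru)^2\lesssim\int_\Omega|\nabla(\zeta_ru)|^2\lesssim1+X_r^2 .$$
Hence
$$\mathcal E_r(t)=c_pkS+\tfrac12X_r(t)^2+o(1)\big(1+X_r(t)^2\big).$$
On the other hand, \eqref{locen} and \eqref{outer} give
$$\mathcal E_r(t)+\tfrac12\int_{T-r^2}^t\int_\Omega u_t^2\zeta_r^2\le\mathcal E_r(T-r^2)+o(1),$$
and $X_r(T-r^2)=o(1)$. We conclude that $\sup_tX_r(t)\to0$ and
\begin{equation}\label{diss}
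\int_{T-r^2}^T\int_{B_r}u_t^2\to0\quad\text{as }r\to0 .
\end{equation}

Let $h=u-\sum U_j$. The bound on $X_r$, Proposition \ref{window}(b) and \eqref{param} show that $\|\nabla h(t)\|_{L^2(B_r)}=o(1)$ for $T-r^2\le t<T$. By \eqref{outer} and the Sobolev inequality, the same is true of $\|h(t)\|_{L^{2^*}(B_r)}$. Since $h(t)\to u_*$ in $C^1$ away from the origin, there is $\varrho>0$ such that
\begin{equation}\label{resol}
u(t)-\sum_{j=1}^kU_j(t)\to u_*\quad\text{in }H^1(B_\varrho).
\end{equation}

\subsection{The state $(0,k)$: there is only one bubble}

Suppose that $k\ge2$. By \eqref{param}, $\delta(t)=\min_{i\ne j}\delta_{ij}(t)\to0$.

\emph{Step 1. Choice of the time intervals.} For large $m$, let $t_m$ be the first time at which $\delta=2^{-m}$. Since $\sum(t_{m+1}-t_m)<\infty$, along a subsequence
\begin{equation}\label{short}
m\,(t_{m+1}-t_m)\to0 .
\end{equation}
Let $t_m'\le t_{m+1}$ be the first time after $t_m$ at which one of the ratios $\delta_{ij}(t)/\delta_{ij}(t_m)$ equals $\frac12$ or $2$. We may assume that this happens for the pair $(1,2)$. Put $\ell_m=\delta_{12}(t_m)\ge2^{-m}$. After passing to a subsequence, each ratio $\delta_{1j}(t_m)/\ell_m$ is bounded or tends to infinity. Let $\mathcal C$ consist of $1$ and those $j$ for which it is bounded. Then $2\in\mathcal C$.

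Rescale $u$ by the length $L\ell_m$ around $\xi_1(t_m)$, where $L$ is a large constant. From now on we use the rescaled variables, keeping the same names for the times. Let $\eps$ be given by Proposition \ref{virial} for $|\mathcal C|$ bubbles. We may assume that $(\mu_j,\xi_j)(t_m)\to(\mu_j^*,\xi_j^*)$ for $j\in\mathcal C$, and we fix $L$ so that $\mu_j^*+|\xi_j^*|\le\eps/2$.

Fix $\theta>0$ smaller than $\eps/4$, than $1/(4L)$, and than one tenth of the distance between any two distinct points $\xi_j^*$. Let $t_m''$ be the first time after $t_m$ at which
\begin{equation}\label{moved}
|\mu_j(t)-\mu_j(t_m)|+|\xi_j(t)-\xi_j(t_m)|=\theta\quad\text{for some }j\in\mathcal C .
\end{equation}
By the time $t_m'$, the quantity $\delta_{12}$ has changed by at least $1/(2L)$. So $t_m''<t_m'$. Put $J_m=[t_m,t_m'']$.

On $J_m$, every $\delta_{ij}$ changes by a factor of at most $2$. Thus $\mu_j+|\xi_j|\to\infty$ uniformly on $J_m$ for $j\notin\mathcal C$, and these bubbles tend to zero in $C^1(B_2)$. With \eqref{resol}, we obtain
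\begin{equation}\label{close}
\sup_{J_m}\Big\|u-\sum_{j\in\mathcal C}U_j\Big\|_{H^1(B_2)}\to0 .
\end{equation}
So $u$ is an $\eps$-cluster on $J_m$, with the lower bound $-M_m$, where $M_m=M(L\ell_m)^\alpha\to0$. Note that $\log(1/M_m)\lesssim m$. By \eqref{diss} and \eqref{short},
\begin{equation}\label{small}
\int_{J_m}\D^2\to0,\qquad|J_m|\,M_m^{2/\alpha}\log\frac1{M_m}\to0 .
\end{equation}
By \eqref{orth} and \eqref{moved}, $\theta^2\lesssim|J_m|\int_{J_m}\D^2$. Hence $|J_m|\to\infty$.

\emph{Step 2. There is no tower.} We claim that $\sup_{J_m}\mu_j\to0$ for $j\in\mathcal C$. Otherwise $\mu_j\ge c>0$ at some time of $J_m$, along a subsequence. By \eqref{orth} and \eqref{small}, $\mu_j\ge c/2$ on a subinterval whose length tends to infinity. There $H\gtrsim\mm\gtrsim1$. Integrating \eqref{v3} contradicts $0\le Y\lesssim1$.

It follows from this and \eqref{close} that $\sup_{J_m}Y\to0$. Integrating \eqref{v4} and using \eqref{small}, we obtain
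\begin{equation}\label{neck}
\int_{J_m}\big(A^2+M_m^2+\D^2\big)\,dt\to0 .
\end{equation}

\emph{Step 3. There is no motion.} We may assume that the same index $j$ realizes \eqref{moved} for all $m$. Put $x_*=\xi_j^*$ and $\mathcal C'=\{i\in\mathcal C:\xi_i^*=x_*\}$. For $i\in\mathcal C'\setminus\{j\}$ we have $\delta_{ij}(t_m)\to0$, and hence $\delta_{ij}\to0$ uniformly on $J_m$. The centers of the bubbles in $\mathcal C'$ stay within $\theta+o(1)$ of $x_*$. The other centers stay outside $B_{8\theta}(x_*)$.

So $u\to0$ in $L^{p+1}(\Sigma_{5\theta}(x_*)\setminus\Sigma_{2\theta}(x_*))$, uniformly on $J_m$. Let $\mathcal A=B_{4\theta}(x_*)\setminus B_{3\theta}(x_*)$. Lemma \ref{local} with $V=0$ gives
$$\|u\|_{H^1(\mathcal A)}\le C_\theta\,(A+M_m+\D).$$

Let $\chi$ be a cut-off function equal to $1$ on $B_{3\theta}(x_*)$ and supported in $B_{4\theta}(x_*)$. For a unit vector $e$ tangent to $\Sigma$, put $\phi=\chi\,e\cdot(x-x_*)$ and
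$$\mathcal M(t)=\int_\Omega\tfrac12|\nabla u|^2\phi-\int_\Sigma G(u)\phi .$$
We have $\nabla\phi=\chi e+(e\cdot(x-x_*))\nabla\chi$. Insert this in \eqref{locen}, and use \eqref{stress} for the term $\int u_t\chi\partial_eu$. Apart from $\int u_t^2\phi$, all the resulting integrals are supported in $\overline{\mathcal A}$. Since $\|u\|_{H^1(\mathcal A)}$ is bounded, we get
$$|\dot{\mathcal M}|\le C_\theta\big(\D^2+\|u\|^2_{H^1(\mathcal A)}\big).$$
By \eqref{neck}, $\mathcal M(t_m'')-\mathcal M(t_m)\to0$. But by \eqref{close} and Step 2,
$$\mathcal M(t)=c_pS\,|\mathcal C'|\;e\cdot(\xi_j(t)-x_*)+o(1)\quad\text{uniformly on }J_m .$$
As $e$ is arbitrary, $\xi_j(t_m'')-\xi_j(t_m)\to0$. Since also $\mu_j\to0$, this contradicts \eqref{moved}.

Hence $k=1$, and (ii) follows from \eqref{param} and \eqref{resol}. This proves Theorems \ref{thm2} and \ref{thm1}.\qed

\subsection{Proof of the corollaries}

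\begin{proof}[Proof of Corollary \ref{cor1}]
For each $T'<T$, we have $u(x,t)\to0$ as $|x|\to\infty$, uniformly for $t\le T'$. By Lemma \ref{epsreg} at a fixed scale, and \eqref{interior}, $u$ is bounded outside a compact set. So the blow-up set is compact. Points of kind (ii) are isolated, and they cannot accumulate at a point of kind (i), because of the Type I bound. Hence there are finitely many. If there are none, a finite covering gives the global Type I bound. The last statement follows from (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We first show that $u$ is bounded below near $(q,T)$. This needs proof only for odd $F$. Then $u_-=\max(-u,0)$ is a subsolution of the same problem, and $u_-\le|u-\sum U_j|$. So $\|u_-(t)\|_{L^{2^*}(B_r(q))}$ is as small as we wish for small $r$ and $t$ near $T$.

Suppose that $u_-$ is unbounded near $(q,T)$. Select points as in the proof of Lemma \ref{epsreg}, and rescale. We obtain subsolutions which are bounded by $2^\alpha$ in a unit cylinder, equal $1$ at its vertex, and have small $L^{2^*}$ norm. This contradicts the local maximum principle.

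So Theorem \ref{thm2} applies. Alternative (i) is impossible, since $u$ is bounded in $L^{2^*}(B_\varrho(q))$ while $\kappa\notin L^{2^*}(\Omega)$. By (ii), $\sum_jU_j-U_{\mu,\xi}$ converges strongly in $L^{2^*}$ near $q$, and its weak limit is zero. Since $(\sum_jU_j)^{2^*}\ge\sum_jU_j^{2^*}$, we must have $k=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} S. Aryan, \emph{Continuous-in-time bubbling for the energy-critical heat flow}, arXiv:2512.18840.

\bibitem{BK} H. Brezis and T. Kato, \emph{Remarks on the Schr\"odinger operator with singular complex potentials}, J. Math. Pures Appl. 58 (1979).

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{Ch} P. Cherrier, \emph{Probl\`emes de Neumann non lin\'eaires sur les vari\'et\'es riemanniennes}, J. Funct. Anal. 57 (1984).

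\bibitem{CF} M. Chleb\'ik and M. Fila, \emph{Some recent results on blow-up on the boundary for the heat equation}, Banach Center Publ. 52 (2000).

\bibitem{CDZ} K.-S. Chou, S.-Z. Du and G.-F. Zheng, \emph{On partial regularity of the borderline solution of semilinear parabolic problems}, Calc. Var. Partial Differential Equations 30 (2007).

\bibitem{CMR} C. Collot, F. Merle and P. Rapha\"el, \emph{Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions}, Comm. Math. Phys. 352 (2017).

\bibitem{dPMW} M. del Pino, M. Musso and J. Wei, \emph{Type II blow-up in the 5-dimensional energy critical heat equation}, Acta Math. Sin. (Engl. Ser.) 35 (2019).

\bibitem{dPMWZ} M. del Pino, M. Musso, J. Wei and Y. Zhou, \emph{Type II finite time blow-up for the energy critical heat equation in $\R^4$}, Discrete Contin. Dyn. Syst. 40 (2020).

\bibitem{FWZ} X. Fang, J. Wei and Y. Zheng, \emph{Finite time blow up solutions for heat equations with Neumann boundary conditions on $\R^4_+$}, arXiv preprint, November 2025.

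\bibitem{FHV} S. Filippas, M. A. Herrero and J. J. L. Vel\'azquez, \emph{Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity}, Proc. R. Soc. Lond. A 456 (2000).

\bibitem{Ge} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. 3 (1998).

\bibitem{GK1} Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{GK2} Y. Giga and R. V. Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J. 36 (1987).

\bibitem{Ha5} J. Harada, \emph{A higher speed type II blowup for the five dimensional energy critical heat equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020).

\bibitem{Ha6} J. Harada, \emph{A type II blowup for the six dimensional energy critical heat equation}, Ann. PDE 6 (2020).

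\bibitem{JS} R. L. Jerrard and H. M. Soner, \emph{Dynamics of Ginzburg--Landau vortices}, Arch. Ration. Mech. Anal. 142 (1998).

\bibitem{KM} K. Kim and F. Merle, \emph{Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation}, arXiv:2601.12517.

\bibitem{TK} T. Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions}, arXiv:2608.22447.

\bibitem{Le} H. A. Levine, \emph{Some nonexistence and instability theorems for solutions of formally parabolic equations of the form $Pu_t=-Au+\mathcal F(u)$}, Arch. Ration. Mech. Anal. 51 (1973).

\bibitem{LZ} Y. Y. Li and M. Zhu, \emph{Uniqueness theorems through the method of moving spheres}, Duke Math. J. 80 (1995).

\bibitem{MM} H. Matano and F. Merle, \emph{On nonexistence of type II blowup for a supercritical nonlinear heat equation}, Comm. Pure Appl. Math. 57 (2004).

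\bibitem{MTZ} H. Miura, J. Takahashi and Y. Zhou, \emph{Type I blow-up and energy collapsing for the energy-critical nonlinear heat equation in higher dimensions}, arXiv:2612.41244.

\bibitem{Qu} P. Quittner, \emph{An optimal Liouville theorem for the linear heat equation with a nonlinear boundary condition}, arXiv:2009.13923.

\bibitem{Sch} R. Schweyer, \emph{Type II blow-up for the four dimensional energy critical semi linear heat equation}, J. Funct. Anal. 263 (2012).

\bibitem{ST} P. R. Stinga and J. L. Torrea, \emph{Regularity theory and extension problem for fractional nonlocal parabolic equations and the master equation}, SIAM J. Math. Anal. 49 (2017).

\bibitem{WW} K. Wang and J. Wei, \emph{Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation}, arXiv:2101.07186.

\bibitem{WYZZ} J. Wei, Z. Ye, X. Zeng and Q. Zhang, \emph{Co-existence of Type II blow-ups with multiple blow-up rates for five-dimensional heat equation with critical nonlinear boundary conditions}, arXiv:2404.11134.

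\end{thebibliography}

\end{document}
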